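\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\He}{\mathrm{He}}
\newcommand{\KLD}{\mathrm{D}_{\mathrm{KL}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Gaussian mixtures with unknown covariances]{Minimax Rates for Gaussian Mixtures with Unknown Covariances}
\author{Claude}
\date{Autonomous unpublished manuscript}

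\begin{abstract}
We determine how accurately a mixture of $k$ Gaussians on $\R^d$ can be recovered from $n$ samples when the weights, means and covariances are all unknown and no separation is assumed.
For every fixed $k\ge2$ and bounded parameters, the minimax Wasserstein error for the mixing measure is of order $(d^2/n)^{1/4}+n^{-1/(8k-4)}$, uniformly in $d\le\sqrt n$.
For the means alone the order is $(d/n)^{1/(4k)}+n^{-1/(8k-4)}$.
To our knowledge, the exponent was previously known only for $k=2$, even on the line.
The proofs rest on a sharp moment comparison inequality and on the principle that, after Gaussian smoothing, the first unmatched moment decides how well two distributions can be told apart.
\end{abstract}

\maketitle

\section{Introduction}
Given $n$ independent samples from a mixture
\begin{equation}\label{eq:mixture}
\sum_{j=1}^k w_j\,\cN(\mu_j,\Sigma_j)
\end{equation}
on $\R^d$, how accurately can its parameters be recovered?
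The problem goes back to Pearson \cite{Pea}, who fitted two components on the line by solving moment equations.
Since components may collide and weights may vanish, it is customary to measure the error by the Wasserstein distance $W_1$ between mixing measures.

When all the covariances equal the identity, the answer is known.
Heinrich and Kahn \cite{HK} found the minimax rate $n^{-1/(4k-2)}$ on the line, and Doss, Wu, Yang and Zhou \cite{DWYZ} showed that in $\R^d$ it is
\begin{equation}\label{eq:location}
(d/n)^{1/4}+n^{-1/(4k-2)}.
\end{equation}
Much less is known about the full model \eqref{eq:mixture}, in which a spread of the means can be disguised by a change of the variances.
Hardt and Price \cite{HP} proved that the rate for two components on the line is $n^{-1/12}$, and gave the lower bound $n^{-1/(6k-2)}$ for $k$ components.
This leaves two questions, of which the first is raised by Wu and Yang \cite{WY}:
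\begin{enumerate}
\item What is the minimax rate for $k$ components with unknown variances?
\item How does this rate depend on the dimension?
\end{enumerate}

We answer both. For bounded parameters, with the Euclidean norm on means and the Frobenius norm on covariances, the counterpart of \eqref{eq:location} is
\begin{equation*}
(d^2/n)^{1/4}+n^{-1/(8k-4)}.
\end{equation*}
The upper and lower bounds match up to constants that do not depend on $d$ or $n$.

Our starting point is the work of Chen and Niles-Weed \cite{CNW}.
By expanding the generating function of the Hermite polynomials, they show that the distance between two heavily smoothed measures is governed by the first moment at which the measures differ.
A tight cluster of components in \eqref{eq:mixture} is, after rescaling, a heavily smoothed mixture.
This suggests that the rate is decided by the number of moments that two mixtures with different means can share.
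We show that this number is exactly $4k-3$, and then prove that no arrangement of clusters, at any collection of scales, is harder.

\subsection{Related work}
Kalai, Moitra and Valiant \cite{KMV} bounded the number of zeros of a linear combination of Gaussian densities.
It follows that $4k-2$ moments identify a mixture of $k$ Gaussians on the line, and Moitra and Valiant \cite{MV} made this quantitative with a non-sharp exponent.
Belkin and Sinha \cite{BS} obtained polynomial learnability from the Hilbert basis theorem.
We combine these two tools in Section~\ref{sec:line}.
The passage from one scale to the next is in the spirit of the cluster trees of \cite{HK}, and the resulting inequality extends the moment comparison of \cite{WY} for location mixtures.

Smoothing a pair of mixtures with matching moments is also how the lower bounds of \cite{HP} are proved.
Our improvement from $6k-2$ to $8k-4$ comes from a different construction of the pair.
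Ho and Nguyen \cite{HN} studied a fixed mixture fitted with too many components.
Their rates are pointwise rather than uniform, but the polynomial system behind them reappears in \eqref{eq:point}.

In high dimension we follow the plan of \cite{DWYZ}: find a subspace of bounded dimension, and then estimate within it on a fresh sample.
Both steps need new arguments here.
The second moment no longer reveals the span of the means, and projecting the covariances onto a space of matrices does not correspond to any projection of the data.
Hermite moments of mixtures with arbitrary covariances were used for robust estimation in \cite{LM,BDJKKV}, without sharp exponents.
Estimating the density is a different problem, whose rate is $\sqrt{kd^2/n}$ up to logarithms \cite{ABHLMP}.

\subsection{Notation}
We write $\Sym$ for the real symmetric $d\times d$ matrices, with inner product $\la A,B\ra=\tr(AB)$, Frobenius norm $\|\cdot\|_F$ and operator norm $\|\cdot\|_\op$.
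Distances in $\Sym$ refer to $\|\cdot\|_F$.
We set $A[u]=u^\top Au$, $\ell_u(x)=u^\top x$ and $Q_A(x)=A[x]$, also for complex $u$.
For a subspace $Z$, the orthogonal projection is $\Pi_Z$, and $A_Z=\Pi_ZA\Pi_Z$.
The monic Hermite polynomials are $\He_r$.

Constants $c,C$ and those implicit in $\lesssim$ and $\asymp$ depend only on the parameters $k$ and $R$ introduced below, or on $N$ and $R$ in statements about $N$ atoms. Further dependence is shown by a subscript.

\section{Setting and main results}
Fix $k\ge2$ and $R>0$. We write covariances as $I+\Delta$ and let
\begin{equation*}
\Theta=\{\theta=(\mu,\Delta)\in\R^d\times\Sym:\ |\mu|\le R,\ \|\Delta\|_F\le R,\ I+\Delta\succeq0\},
\end{equation*}
with the metric $|\mu-\mu'|+\|\Delta-\Delta'\|_F$.
Let $\cG$ be the set of probability measures on $\Theta$ with at most $k$ atoms.
We observe $n$ independent samples from
\begin{equation*}
P_G=\int\cN(\mu,I+\Delta)\,dG(\theta),\qquad G\in\cG.
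\end{equation*}

\subsection{The minimax rate for the mixing measure}
Our main result is the following.

\begin{Th}\label{th:main}
For all $n,d\ge1$,
\begin{equation*}
\inf_{\hat G}\sup_{G\in\cG}\E\,W_1(\hat G,G)\asymp\min\Big\{1,\ \Big(\frac{d^2}{n}\Big)^{\frac14}+n^{-\frac1{8k-4}}\Big\}.
\end{equation*}
\end{Th}

Equivalently, a small error $\eps$ requires, and can be achieved with, a number of samples of order $d^2\eps^{-4}+\eps^{-(8k-4)}$.
For $k=2$ and $d=1$ this is the exponent $12$ of \cite{HP}.
The upper bound is proved in Section~\ref{sec:upper} and the lower bound in Section~\ref{sec:lower}.
We do not claim that the estimator is computationally efficient, and the dependence of the constants on $k$ is not explicit.

\subsection{The minimax rate for the means}
Let $\bar G$ denote the law of $\mu$ under $G$. It can be estimated well before the covariances can.

\begin{Th}\label{th:means}
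For all $n,d\ge1$,
\begin{equation*}
\inf_{\hat\Gamma}\sup_{G\in\cG}\E\,W_1(\hat\Gamma,\bar G)\asymp\min\Big\{1,\ \Big(\frac{d}{n}\Big)^{\frac1{4k}}+n^{-\frac1{8k-4}}\Big\}.
\end{equation*}
\end{Th}

In contrast with \eqref{eq:location}, the exponent of $d/n$ now depends on $k$.

\subsection{Moment comparison on the line}
Define the heat polynomials $h_r$ by
\begin{equation*}
\sum_{r\ge0}h_r(a,b)\frac{t^r}{r!}=e^{at+bt^2/2},\qquad (a,b)\in\R^2.
\end{equation*}
For $b\ge0$ they are the moments of $\cN(a,b)$, and $h_r(a,-1)=\He_r(a)$.
For a finitely supported signed measure $\lambda$ on $\R^2$, put $m_r(\lambda)=\int h_r\,d\lambda$.
We give $\R^2$ the metric
\begin{equation*}
\varrho\big((a,b),(a',b')\big)=|a-a'|+|b-b'|^{1/2},
\end{equation*}
and write $\mathcal B_R$ for its closed ball of radius $R$ about the origin.

\begin{Th}\label{th:comparison}
Let $N\ge2$, and let $G,G'$ be probability measures on $\mathcal B_R$ whose supports together contain at most $N$ points. Then they have a coupling $\pi$ with
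\begin{equation*}
\int\varrho^{2N-2}\,d\pi\lesssim\max_{r\le2N-2}|m_r(G)-m_r(G')|.
\end{equation*}
\end{Th}

Two cases matter for us. For two $k$-atomic measures the exponent is $4k-2$. For a $k$-atomic measure and the point mass at the origin, we may take $N=k+1$ and obtain
\begin{equation}\label{eq:point}
\int|a|^{2k}\,dG\lesssim\max_{1\le r\le2k}|m_r(G)|.
\end{equation}
The Gauss--Hermite quadrature rule shows that \eqref{eq:point} is sharp. The first case is sharp as well, even for the means.

\begin{Th}\label{th:pair}
For every $k\ge2$ there are $k$-atomic probability measures $G,G'$ on $\R\times(0,\infty)$ such that $m_r(G)=m_r(G')$ for all $r\le4k-3$, and the laws of $a$ under $G$ and $G'$ differ.
\end{Th}

The last clause is essential. Centered scale mixtures also share $4k-3$ moments, but they only give the lower bound $n^{-1/(4k-2)}$.
Theorem~\ref{th:comparison} is proved in Section~\ref{sec:line} and Theorem~\ref{th:pair} in Section~\ref{sec:lower}.

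\section{Moment comparison via sign changes}\label{sec:line}
In this section we prove Theorem~\ref{th:comparison}.
Let $\cM(R)$ be the set of signed measures on $\mathcal B_R$ with at most $N$ atoms, and put
\begin{equation*}
\|\lambda\|=\max_{r\le2N-2}|m_r(\lambda)|,\qquad F_\lambda(t)=\sum_{r\ge0}m_r(\lambda)\frac{t^r}{r!}.
\end{equation*}
Translating $\lambda$ by $(a,b)\in\mathcal B_R$ multiplies $F_\lambda$ by $e^{at+bt^2/2}$, and so changes $\|\lambda\|$ by a bounded factor.
The dilation $(a,b)\mapsto(sa,s^2b)$ multiplies $\varrho$ by $s$ and $m_r$ by $s^r$.

We use the following form of a lemma from \cite{KMV}. Its proof is recalled in Section~\ref{sec:aux}.

\begin{Lemma}\label{lem:signs}
A real linear combination of $N$ Gaussian densities on $\R$ changes sign at most $2N-2$ times.
\end{Lemma}

\subsection{Estimates at unit scale}
The first $2N-2$ moments control all the others linearly, however close together the atoms are.

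\begin{Lemma}\label{lem:all}
For every $r$ and every $\lambda\in\cM(R)$, we have $|m_r(\lambda)|\lesssim_r\|\lambda\|$.
\end{Lemma}

\begin{proof}
Each $m_r$ is a polynomial in the $3N$ weights and coordinates of $\lambda$.
By the Hilbert basis theorem, all of them lie in the ideal generated by $m_0,\dots,m_{r_1}$, for some $r_1=r_1(N)$.
Since they are linear in the weights, we may normalize the weights to be bounded, and so
\begin{equation}\label{eq:hilbert}
|m_r(\lambda)|\lesssim_r\max_{j\le r_1}|m_j(\lambda)|,\qquad\lambda\in\cM(R).
\end{equation}
If the lemma fails, there are $\lambda_i\in\cM(R)$ with $\max_{j\le r_1}|m_j(\lambda_i)|=1$ and $\|\lambda_i\|\to0$.
By \eqref{eq:hilbert}, along a subsequence $F_{\lambda_i}$ converges coefficientwise to a nonzero formal series $F$, which is divisible by $t^{2N-1}$.

Fix $T>R^2$, and let $f_i$ be the density of the signed measure $\int\cN(a,T+b)\,d\lambda_i$.
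Its moment generating function is $e^{Tt^2/2}F_{\lambda_i}(t)$.
Hence $\Lambda(P)=\lim_i\int Pf_i$ exists for every polynomial $P$, and it vanishes if $\deg P\le2N-2$.
By Lemma~\ref{lem:signs} there are polynomials $q_i$ of degree at most $2N-2$, with only real roots and with unit coefficient vectors, such that $q_if_i\ge0$.
We may assume that $q_i\to q$. Then $q\ne0$ has only real roots.
By the Cauchy--Schwarz inequality,
\begin{equation*}
\Lambda(qP)^2\le\Lambda(q)\,\Lambda(qP^2)=0\qquad\text{for all }P.
\end{equation*}
This says that $q(d/dt)$ annihilates the series $e^{Tt^2/2}F(t)$.
That series is therefore the Taylor series of a nonzero finite sum $\sum_jP_j(t)e^{x_jt}$, with $P_j$ polynomials and $x_j$ real.
The same holds for $T+1$.
Thus $e^{t^2/2}$ is a quotient of two such sums, which contradicts its growth as $t\to+\infty$.
\end{proof}

It follows that well separated groups of atoms cannot cancel each other.

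\begin{Lemma}\label{lem:split}
Let $\lambda\in\cM(1)$, and let $S$ be a set of its atoms at distance at least $1/N$ from the others. Then $\|\lambda|_S\|\lesssim\|\lambda\|$.
\end{Lemma}

\begin{proof}
Otherwise there are examples $(\lambda_i,S_i)$ with $\|\lambda_i\|/\|\lambda_i|_{S_i}\|\to0$.
Pass to a subsequence along which the atoms converge, and write $\lambda_i=\sum_j\lambda_i^j$ by grouping them according to their distinct limits $(a_j,b_j)$.
For large $i$, the set $S_i$ is a union of groups.
After normalizing so that $\max_j\|\lambda_i^j\|=1$, we therefore have $\|\lambda_i\|\to0$.

Translate $\lambda_i^j$ by $-(a_j,b_j)$. The result $\nu_i$ lies in $\cM(s_i)$ for some $s_i\downarrow0$.
Dilating by $1/s_i$ and applying Lemma~\ref{lem:all} gives
\begin{equation*}
|m_r(\nu_i)|\lesssim_rs_i^{\,r-(2N-2)}\|\nu_i\|\to0,\qquad r>2N-2.
\end{equation*}
Along a further subsequence, $F_{\lambda_i^j}$ thus converges coefficientwise to $P_j(t)e^{a_jt+b_jt^2/2}$, where the $P_j$ are polynomials and are not all zero.
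By Lemma~\ref{lem:all}, every moment of $\lambda_i$ tends to zero, so $\sum_jP_j(t)e^{a_jt+b_jt^2/2}=0$.
This is impossible, because one nonzero term dominates the rest as $t\to+\infty$.
\end{proof}

\subsection{Passage to all scales}

\begin{Prop}\label{prop:mass}
Let $\lambda\in\cM(R)$ and $0<g\le2R$. If a set $S$ of its atoms is at distance at least $g$ from the others, then
\begin{equation*}
|\lambda(S)|\lesssim g^{-(2N-2)}\|\lambda\|.
\end{equation*}
\end{Prop}

\begin{proof}
We keep $N$ fixed and induct on the number of atoms, for all $R$ at once.
The claim is clear if $S$ contains no atom or every atom.
Otherwise the support has diameter $s\in[g,2R]$.
Translate one atom to the origin and dilate by $1/s$.
This gives $\nu\in\cM(1)$ with $\|\nu\|\lesssim s^{-(2N-2)}\|\lambda\|$.
The support of $\nu$ has diameter one, so it splits into two nonempty parts at distance at least $1/N$.
Apply Lemma~\ref{lem:split} to each part, and then the induction hypothesis with gap $g/s$.
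We obtain $|\lambda(S)|\lesssim(s/g)^{2N-2}\|\nu\|$, as required.
\end{proof}

Theorem~\ref{th:comparison} follows from Proposition~\ref{prop:mass}, applied to $\lambda=G-G'$, and the next lemma, which is proved in Section~\ref{sec:aux}.

\begin{Lemma}\label{lem:tree}
Let $G,G'$ be probability measures on a metric space with at most $N$ points, and let $q\ge1$. They have a coupling $\pi$ with
\begin{equation*}
\int\dist^q\,d\pi\le N^q\max_S|G(S)-G'(S)|\dist(S,S^c)^q,
\end{equation*}
where $S$ ranges over nonempty proper subsets.
\end{Lemma}

\section{Dimension reduction via Hermite statistics}\label{sec:reduction}
Applying Theorem~\ref{th:comparison} in every direction would give the rate $(d/n)^{1/(8k-4)}$ for the means, which is too slow.
In this section we show that a preliminary estimate confines the parameters to the neighborhood of spaces of bounded dimension.
The four lemmas stated here are proved in Section~\ref{sec:aux}.

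\subsection{Preliminaries}
As in \cite{CNW}, let $\eta(x,z)=\exp(\la x,z\ra-|z|^2/2)$. For a polynomial $P$ on $\R^d$, define
\begin{equation*}
H_P(x)=P(\partial_z)\eta(x,z)\big|_{z=0},\qquad L_\theta(P)=P(\partial_z)e^{\la\mu,z\ra+\Delta[z]/2}\big|_{z=0},
\end{equation*}
and $L_\lambda=\int L_\theta\,d\lambda$. If $X\sim P_G$, then $\E H_P(X)=L_G(P)$.
The functional $L_\theta$ is given by Wick's formula for a Gaussian vector with mean $\mu$ and covariance $\Delta$, whether or not $\Delta$ is positive. We need three consequences.
\begin{enumerate}
\item[(W1)] $L_\theta(\ell_u^r)=h_r(\mu^\top u,\Delta[u])$ for all $u\in\mathbb C^d$.
\item[(W2)] Suppose $x^\top\Delta x'=0$ for all $x\in U$ and $x'\in U'$. If $P$ is a polynomial in the $\ell_x$, $x\in U$, and $P'$ is one in the $\ell_{x'}$, $x'\in U'$, then $L_\theta(PP')=L_\theta(P)L_\theta(P')$.
\item[(W3)] If $A_i\mu=0$ for all $i$, then $L_\theta(Q_{A_1}\cdots Q_{A_l})-\prod_i\la\Delta,A_i\ra$ is a sum of at most $(2l)!$ products of \emph{cycles} $\tr(\Delta A_{i_1}\cdots\Delta A_{i_q})$. Each product uses every index once and contains a cycle with $q\ge2$.
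\end{enumerate}

For subspaces $U\subset\R^d$ and $\cA\subset\Sym$, let
\begin{equation*}
\|\lambda\|_{U,\cA}=\sup\big|L_\lambda(\ell_{u_1}\cdots\ell_{u_i}Q_{A_1}\cdots Q_{A_j})\big|,
\end{equation*}
where $i+2j\le8k$ and the vectors and matrices range over the unit balls of $U$ and $\cA$. We abbreviate
\begin{equation*}
\delta(\lambda)=\|\lambda\|_{\R^d,0},\qquad\xi(\lambda)=\|\lambda\|_{\R^d,\Sym}.
\end{equation*}
The only probabilistic input to the upper bounds is the following.

\begin{Lemma}\label{lem:estimate}
Given finitely many pairs $(U_i,\cA_i)$ and weights $\omega_i>0$, there is an estimator $\hat G$, taking finitely many values in $\cG$, such that for all $G\in\cG$,
\begin{equation*}
\E\sum_i\omega_i\|\hat G-G\|_{U_i,\cA_i}\lesssim\sum_i\omega_i\sqrt{\frac{1+\dim U_i+\dim\cA_i}{n}}.
\end{equation*}
\end{Lemma}

The remaining tools are from linear algebra.

\begin{Lemma}\label{lem:direction}
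Given $J$ linear or quadratic forms $p_i$ on a nonzero Euclidean space, there is a unit vector $u$ with $|p_i(u)|\ge c_J\max_{|x|=1}|p_i(x)|$ for all $i$. The constant $c_J>0$ depends only on $J$.
\end{Lemma}

Given $\Delta_1,\dots,\Delta_N\in\Sym$, call two vectors $x,x'$ \emph{decoupled} if $\la x,x'\ra=0$ and $x^\top\Delta_jx'=0$ for all $j$.

\begin{Lemma}\label{lem:pivot}
Every subspace $U\subset\R^d$ contains pairwise decoupled vectors $v_1,\dots,v_N$, each of norm one or zero, with the following property. If $U'$ is the space of vectors in $U$ that are decoupled from every $v_i$, then
\begin{equation*}
\|e_{U'}\|_\op\le2^N\max_i|e[v_i]|\qquad\text{for all }e\in\operatorname{span}(\Delta_1,\dots,\Delta_N).
\end{equation*}
\end{Lemma}

We call $v_1,\dots,v_N$ a \emph{group of pivots}. The codimension of $U'$ in $U$ is at most $N(N+1)$.

\begin{Lemma}\label{lem:multi}
Let $T$ be a $q$-linear form on a real vector space of dimension at most $N$, and let $\Phi_1,\dots,\Phi_q$ be compact sets of linear functionals with
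\begin{equation*}
|T(e_1,\dots,e_q)|\le\tau\prod_{i=1}^q\max_{\phi\in\Phi_i}|\phi(e_i)|.
\end{equation*}
Then $T$ is a linear combination of at most $N^q$ products $\phi_1(e_1)\cdots\phi_q(e_q)$, $\phi_i\in\Phi_i$, with coefficients at most $\tau$ in absolute value.
\end{Lemma}

\subsection{Construction of the subspaces}

\begin{Prop}\label{prop:reduction}
For each $G_1\in\cG$ there are nonzero subspaces $V\subset\R^d$ and $E\subset\Sym$, of dimension at most $C$, and a function $\kappa:\Theta\to[0,\infty)$, such that
\begin{equation}\label{eq:norming}
\|\Delta-\Delta'\|_\op\lesssim\|(\Delta-\Delta')_V\|_\op+\kappa(\theta)+\kappa(\theta'),\qquad\theta,\theta'\in\Theta,
\end{equation}
and such that, for every $G\in\cG$ and $\lambda=G-G_1$,
\begin{align}
\int\kappa\,dG&\lesssim\delta(\lambda)^{\frac1{2k-1}},\label{eq:kappa}\\
\int\dist(\mu,V)\,dG&\lesssim\delta(\lambda)^{\frac1{2k}},\label{eq:V}\\
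\int\dist(\Delta,E)\,dG&\lesssim\xi(\lambda)^{\frac12}+\delta(\lambda)^{\frac1{2k-1}}.\label{eq:E}
\end{align}
\end{Prop}

\begin{proof}
Let $E_0$ be the span of the matrices of the atoms of $G_1$, and put $p=20k^2$.
Apply Lemma~\ref{lem:pivot} for these matrices $2p+1$ times, starting from $\R^d$ and passing each time from $U$ to $U'$.
The final subspace $Z_0$ has bounded codimension. We claim that
\begin{equation}\label{eq:robust}
\|e_{Z_0}\|_\op\le2^k\|e_Z\|_\op\qquad\text{whenever }e\in E_0\text{ and }\operatorname{codim}Z\le p.
\end{equation}
Indeed, suppose $e_{Z_0}\ne0$. Each group contains a pivot $v$ with $|e[v]|\ge2^{-k}\|e_{Z_0}\|_\op$, and $p+1$ of these values have the same sign.
The corresponding pivots are decoupled, so the same lower bound holds for every unit vector in their span. This span meets $Z$ nontrivially, which proves \eqref{eq:robust}.

Take a $\frac12$-net of bounded size in the unit sphere of $(E_0,\|\cdot\|_\op)$, and for each of its elements an eigenvector with eigenvalue $\pm1$.
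Let $V$ be spanned by these eigenvectors, by $Z_0^\perp$, and by the means of $G_1$.
Let $E=E_0+\{e_{Z_0}:e\in E_0\}$. If $V$ or $E$ is zero, replace it by any line.
Let $\kappa(\theta)$ be the operator norm distance from $\Delta$ to the nearest matrix of $G_1$.
Since $\|e\|_\op\le2\|e_V\|_\op$ on $E_0$, the triangle inequality gives \eqref{eq:norming}.

From now on, means and decoupling refer to all the atoms of $G$ and $G_1$, so that $N=2k$.

\emph{Proof of \eqref{eq:kappa}.}
By Lemma~\ref{lem:direction}, there is a unit vector $u$ with $|(\Delta-\Delta')[u]|\gtrsim\|\Delta-\Delta'\|_\op$ for all pairs of atoms.
Apply Theorem~\ref{th:comparison} to the images of $G$ and $G_1$ under $\theta\mapsto(\la\mu,u\ra,\Delta[u])$, and lift the coupling to $\Theta$.
By (W1), we get $\int\|\Delta-\Delta'\|_\op^{2k-1}d\pi\lesssim\delta(\lambda)$, and \eqref{eq:kappa} follows.

\emph{Proof of \eqref{eq:V}.}
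Let $u\perp V$ be a unit vector. We look for a complex direction that sees the same means as $u$, and in which $G_1$ collapses to one point.
Apply Lemma~\ref{lem:pivot} to the space $U$ of vectors orthogonal to all means and decoupled from $u$.
The resulting $U'$ has codimension at most $p$, and $u\in Z_0$. Hence, by \eqref{eq:robust},
\begin{equation*}
|e[u]|\le\|e_{Z_0}\|_\op\lesssim\|e_{U'}\|_\op\lesssim\max_i|e[v_i]|,\qquad e\in E_0.
\end{equation*}
By the Hahn--Banach theorem, there are real $\alpha_i$ with $\sum_i|\alpha_i|\lesssim1$ and $e[u]+\sum_i\alpha_ie[v_i]=0$ on $E_0$.
Put $z=u+\sum_i\sqrt{\alpha_i}\,v_i\in\mathbb C^d$. For every atom, the numbers
\begin{equation*}
\mu^\top z=\la\mu,u\ra,\qquad\Delta[z]=\Delta[u]+\sum_i\alpha_i\Delta[v_i]
\end{equation*}
are real and bounded, and both vanish for the atoms of $G_1$.
Expanding $\ell_z^r$ shows that $|L_\lambda(\ell_z^r)|\lesssim\delta(\lambda)$ for $r\le2k$.
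Thus (W1) and \eqref{eq:point} give $\int|\la\mu,u\ra|^{2k}dG\lesssim\delta(\lambda)$.
Choosing $u$ along $\mu-\Pi_V\mu$ for each atom of $G$ in turn yields \eqref{eq:V}.

\emph{Proof of \eqref{eq:E}.}
Starting from the orthogonal complement of the means, apply Lemma~\ref{lem:pivot} twice.
We get groups $(v_i)$ and $(v_j')$, and a final subspace $Z$ of codimension at most $p$.
Let $B=B_Z$ satisfy $\|B\|_F\le1$. For every atom,
\begin{equation*}
L_\theta(Q_B^2)=\la\Delta,B\ra^2+2\tr(\Delta B\Delta B).
\end{equation*}
We have $|\tr(eBe'B)|\le\|e_Z\|_\op\|e'_Z\|_\op$.
By Lemmas~\ref{lem:pivot} and~\ref{lem:multi}, the last trace is therefore a combination, with bounded coefficients that do not depend on the atom, of the products $\Delta[v_i]\Delta[v'_j]=L_\theta(\ell_{v_i}^2\ell_{v'_j}^2)$.
It follows that
\begin{equation*}
\Big|\int\la\Delta,B\ra^2d\lambda\Big|\lesssim\xi(\lambda).
\end{equation*}
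Let $t(\theta)$ be the distance from $\Delta_Z$ to the space $\{e_Z:e\in E_0\}$.
For each atom of $G$, take $B$ along the component of $\Delta_Z$ orthogonal to that space.
Then $G_1$ contributes nothing to the integral, and we obtain $\int t^2\,dG\lesssim\xi(\lambda)$.

Finally, fix an atom of $G$ and write $\Delta=\Delta'+D$, with $\Delta'\in E_0$ and $\|D\|_\op=\kappa$.
Choose $e\in E_0$ with $\|(D-e)_Z\|_F=t$.
Then $\|e_Z\|_\op\le t+\kappa$, so by \eqref{eq:robust} the matrix $D'=D-e_{Z_0}$ has operator norm at most $C(t+\kappa)$.
Its compression to $Z\cap Z_0$ has Frobenius norm at most $t$, and differs from $D'$ by a matrix of bounded rank.
Hence $\dist(\Delta,E)\le\|D'\|_F\lesssim t+\kappa$. Together with \eqref{eq:kappa}, this proves \eqref{eq:E}.
\end{proof}

\section{Upper bounds}\label{sec:upper}
Since $\Theta$ has bounded diameter, we may assume that $n\ge2$, and in Theorem~\ref{th:main} that $d^2\le n$.
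We split the sample in two.
The first half gives an estimate $G_1$, and hence $V$, $E$ and $\kappa$.
The second half gives $\hat G$, through Lemma~\ref{lem:estimate} applied conditionally on $G_1$.

\subsection{Upper bound for the means}
Choose $G_1$ with $\E\,\delta(G_1-G)\lesssim\sqrt{d/n}$, and then $\hat G$ with
\begin{equation*}
\E\,\delta(\hat G-G)\lesssim\sqrt{d/n},\qquad\E\|\hat G-G\|_{V,0}\lesssim n^{-1/2}.
\end{equation*}
By \eqref{eq:V}, applied to both $G$ and $\hat G$, projecting their means onto $V$ costs at most $C(d/n)^{1/(4k)}$ in expected $W_1$ distance.
By Lemma~\ref{lem:direction}, some unit vector $u\in V$ satisfies $|\la\mu-\mu',u\ra|\gtrsim|\Pi_V(\mu-\mu')|$ for all pairs of atoms.
Theorem~\ref{th:comparison} in the direction $u$ then bounds the distance between the laws of the projected means by $C\|\hat G-G\|_{V,0}^{1/(4k-2)}$.
Jensen's inequality gives the upper bound in Theorem~\ref{th:means}.

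\subsection{Joint moments of means and covariances}
To pair each mean with its covariance, we need joint moments of $\la\mu,u\ra$ and $\la\Delta,B\ra$, for $u\in V$ and $B\in E$, to an accuracy close to $n^{-1/2}$.
The obstacle is that the cycles in (W3) involve entries of $\Delta$ in all directions.
We overcome it by a dyadic decomposition. On a block of dimension $2^m$, the matrices in $E$ have operator norm at most $C2^{-m/2}$, and this offsets the cost of estimating on that block.

Let $(B_i)$ be an orthonormal basis of $E$.
Let $f_1,\dots,f_d$ be orthonormal eigenvectors of $\sum_iB_i^2$, ordered by decreasing eigenvalue. The $j$th eigenvalue is at most $(\dim E)/j$.
For $m\ge0$, let $J_m$ be the span of the $f_j$ with $2^m\le j<2^{m+1}$, and put $\Pi_m=\Pi_{J_m}$.
Then $J_m=0$ for $m>M=\lfloor\log_2d\rfloor$, and
\begin{equation}\label{eq:decay}
\|B\Pi_m\|_\op\lesssim2^{-m/2}\|B\|_F,\qquad B\in E.
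\end{equation}
For $0\le s\le2M$, let $J_{\le s}=\bigoplus_{m\le s}J_m$ and
\begin{equation*}
\cA_s=\{A\in\Sym:\ \Pi_mA\Pi_{m'}=0\text{ whenever }m+m'>s\}.
\end{equation*}
Both spaces have dimension at most $C(s+1)2^s$. Define
\begin{equation*}
\gamma(\lambda)=\sum_{s=0}^{2M}2^{-s/2}\|\lambda\|_{V+J_{\le s},\,E+\cA_s}.
\end{equation*}
We write $x\lessapprox y$ for $x\le C(M+2)^Cy$.

\begin{Prop}\label{prop:joint}
Let $\lambda$ be a signed measure on $\Theta$ with at most $2k$ atoms, and let $u\in V$ be a unit vector. There is a subspace $Z\subset\R^d$ with $\operatorname{codim}Z\lessapprox1$ such that
\begin{equation*}
\Big|\int h_r(\la\mu,u\ra,\Delta[u])\,\la\Delta,B_Z\ra^l\,d\lambda\Big|\lessapprox\gamma(\lambda)
\end{equation*}
for all $B\in E$ with $\|B\|_F\le1$ and all $r+2l\le8k$.
\end{Prop}

\begin{proof}
\emph{Step 1: choice of $Z$.}
Means and decoupling refer to the atoms of $\lambda$.
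For each level $s=0,\dots,2M$ we choose $8k$ groups of pivots, one after another.
Each time, we apply Lemma~\ref{lem:pivot} to the vectors in $J_{\le s}$ that are orthogonal to the means and decoupled from $u$ and from all earlier pivots.
Let $U_*$ consist of the vectors that are orthogonal to the means and decoupled from $u$ and from every pivot, and set
\begin{equation*}
Z=\bigoplus_m(J_m\cap U_*).
\end{equation*}
Then $\operatorname{codim}Z\lesssim(M+1)^2$, and $\Pi_Z$ commutes with each $\Pi_m$.
For every group $(v_i)$ of level $s$ and every $e$ in the span of the matrices of $\lambda$,
\begin{equation}\label{eq:low}
\|e_{Z\cap J_{\le s}}\|_\op\lesssim\max_i|e[v_i]|.
\end{equation}

A \emph{monomial of level $s$} is a function on the atoms of the form
\begin{equation*}
\psi(\theta)=h_r(\la\mu,u\ra,\Delta[u])\prod_{i=1}^p\Delta[v_i]\prod_{j=1}^l\la\Delta,(A_j)_Z\ra,\qquad r+2p+2l\le8k.
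\end{equation*}
Here the $v_i$ are pivots from distinct groups of level at most $s$.
Each $A_j$ lies in the unit ball of $E$, in which case it is \emph{of the first kind}, or in that of $\cA_s$, in which case it is \emph{of the second kind}.
We shall prove that
\begin{equation}\label{eq:claim}
\Big|\int\psi\,d\lambda\Big|\lessapprox2^{s/2}\gamma(\lambda).
\end{equation}
The case $s=0$ contains the proposition. Note that, by \eqref{eq:decay},
\begin{equation}\label{eq:decay2}
\|A_j\Pi_m\|_\op\lesssim2^{-m/2}\quad\text{for }m>s,
\end{equation}
and that the left side is zero if $A_j$ is of the second kind.

\emph{Step 2: the associated polynomial.}
Let $P=\ell_u^r\prod_i\ell_{v_i}^2\prod_jQ_{(A_j)_Z}$. We show that
\begin{equation}\label{eq:poly}
|L_\lambda(P)|\lessapprox2^{s/2}\gamma(\lambda).
\end{equation}
Let $w$ run over an orthonormal basis of $Z^\perp$ whose elements each lie in some $J_m$. For $A=A_j$,
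\begin{equation*}
Q_{A_Z}=Q_A-\sum_w\sum_{m'\le M}\ell_w\,\ell_{\Pi_{m'}(I+\Pi_Z)Aw}.
\end{equation*}
If $w\in J_m$, the vector in the last factor has norm at most $2\|\Pi_{m'}A\Pi_m\|_\op$.
This is at most $2$, and it is at most $C2^{-\max(m,m')/2}$ when $\max(m,m')>s$.
Expanding $P$ thus gives $\lessapprox1$ terms.
In each term, let $s'$ be the maximum of $s$ and the block indices that occur.
The term is then a multiple, by at most $C2^{(s-s')/2}$, of a polynomial admitted in $\|\cdot\|_{V+J_{\le s'},E+\cA_{s'}}$. This proves \eqref{eq:poly}.

\emph{Step 3: expansion of a cycle.}
Consider a cycle of length $q\ge2$, say
\begin{equation*}
\tr\big(\Delta(A_1)_Z\cdots\Delta(A_q)_Z\big),
\end{equation*}
and assign a group of level $s$ to each of its $q$ copies of $\Delta$.
We claim that, as a function on the atoms, the cycle is a linear combination of $\lessapprox1$ products of $q$ factors, with the following properties.
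Each product has a level $s'\in[s,2M]$ and a coefficient of size at most $C2^{(s-s')/2}$.
Each factor is either $\Delta[v]$, with $v$ in the assigned group, or $\la\Delta,A_Z\ra$, with $A$ in the unit ball of $\cA_{s'}$.
If all of $A_1,\dots,A_q$ are of the second kind, then only factors $\Delta[v]$ occur.

Let $\tilde\Pi_s$ be the projection onto $Z\cap J_{\le s}$, and let $\tilde\Pi_m$ be the projection onto $Z\cap J_m$ for $s<m\le M$. These projections sum to $\Pi_Z$.
The cycle is thus the sum, over $\lessapprox1$ choices of indices, of the values $T(\Delta,\dots,\Delta)$ of the forms
\begin{equation*}
T(e_1,\dots,e_q)=\tr\prod_{j=1}^q\big(\tilde\Pi_{m_j}e_j\tilde\Pi_{m'_j}\big)A_j.
\end{equation*}
Call the block $\tilde\Pi_{m_j}e_j\tilde\Pi_{m_j'}$ \emph{low} if $m_j=m_j'=s$, and \emph{high} otherwise.
Let $s'$ be the largest value of $m_j+m_j'$ over the high blocks, or $s'=s$ if there are none. We verify that
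\begin{equation}\label{eq:T}
|T|\lesssim2^{(s-s')/2}\prod_{j\text{ low}}\|\tilde\Pi_se_j\tilde\Pi_s\|_\op\prod_{j\text{ high}}\|\tilde\Pi_{m_j}e_j\tilde\Pi_{m_j'}\|_F.
\end{equation}
A trace of a product is bounded by the Frobenius norms of any two factors times the operator norms of the others.
If all blocks are low, take the Frobenius norms of $A_1$ and $A_2$.
Otherwise, consider a high block that attains $s'$. Since $q\ge2$, its two neighbors are different factors $A_j$. There are two cases.
\begin{itemize}
\item One of its indices is $s$, so that the other is $s'-s>s$. Take the Frobenius norms of the block and of its neighbor on the side of $s$. By \eqref{eq:decay2}, the other neighbor contributes $C2^{(s-s')/2}$.
\item Both indices exceed $s$. By \eqref{eq:decay2}, the two neighbors contribute $C2^{-s'/2}$. Take the Frobenius norms of this block and of any other block. If the latter is low, it has rank at most $2^{s+1}$, so this costs a factor $C2^{s/2}$.
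\end{itemize}
This proves \eqref{eq:T}.

The norm of a low block is bounded by \eqref{eq:low}, using the assigned group.
The norm of a high block is at most the maximum of $|\la e_j,A_Z\ra|$ over the unit ball of $\cA_{s'}$, as one sees by testing against the symmetric part of the block.
Lemma~\ref{lem:multi}, on the span of the matrices of $\lambda$, now gives the expansion.
If all the $A_j$ are of the second kind, then $T=0$ unless all blocks are low, which gives the last assertion.

\emph{Step 4: induction.}
We prove \eqref{eq:claim} for all levels at once, by lexicographic induction on the numbers of factors of the first and of the second kind.
By (W1)--(W3), the difference $L_\theta(P)-\psi(\theta)$ is a bounded sum of terms, each obtained from $\psi$ by joining some of its last $l$ factors into cycles of length at least two.
There are no such terms if $l\le1$.

Expand these cycles by Step 3, assigning distinct groups that are not used in $\psi$. This is possible because $p+l\le4k$.
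We obtain $\lessapprox1$ monomials, each of some level $s'\ge s$ and with a coefficient of size at most $C2^{(s-s')/2}$.
If a cycle contained a matrix of the first kind, the number of factors of that kind has decreased.
Otherwise that number is unchanged, and the number of factors of the second kind has decreased.
The induction hypothesis and \eqref{eq:poly} therefore give \eqref{eq:claim}.
The depth of the induction is bounded in terms of $k$, so the total loss is a bounded power of $M+2$.
\end{proof}

\subsection{Upper bound for the mixing measure}
Put $\eps_0=n^{-1/(8k-4)}$ and $\eps=(d^2/n)^{1/4}+\eps_0$.
Since $\sqrt{d/n}=(d^2/n)^{1/4}\eps_0^{2k-1}$ and $\eps_0\le\eps$, we have
\begin{equation}\label{eq:arith}
(d/n)^{\frac1{4k}}\le\eps,\qquad(d/n)^{\frac1{4k-2}}\le\eps\,\eps_0^{\frac1{2k-1}}.
\end{equation}
Since $d^2\le n$, any quantity that is $\lessapprox1$ is at most $C\eps_0^{-1/(2k-1)}$.

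By Lemma~\ref{lem:estimate}, we can choose $G_1$ and $\hat G$ so that, with $\lambda=\hat G-G$, the random variable
\begin{equation*}
Y=1+\frac{\delta(G_1-G)+\delta(\lambda)}{\sqrt{d/n}}+\frac{\xi(G_1-G)+\xi(\lambda)}{d/\sqrt n}+\sqrt n\,\|\lambda\|_{V,0}+\frac{\sqrt n\,\gamma(\lambda)}{(M+2)^2}
\end{equation*}
has bounded expectation. It suffices to prove that $W_1(\hat G,G)\lesssim Y\eps$.
Let $\zeta(\theta)=\dist(\mu,V)+\dist(\Delta,E)$. Proposition~\ref{prop:reduction} and \eqref{eq:arith} give
\begin{equation}\label{eq:residual}
\int\zeta\,d(G+\hat G)\lesssim Y\eps,\qquad\int\kappa\,d(G+\hat G)\lesssim Y\eps\,\eps_0^{\frac1{2k-1}}.
\end{equation}

By Lemma~\ref{lem:direction}, there are $u\in V$ and $B\in E$ of norm one such that, for all pairs of atoms of $G+\hat G$,
\begin{gather*}
|\la\mu-\mu',u\ra|\gtrsim|\Pi_V(\mu-\mu')|,\qquad|(\Delta-\Delta')[u]|\gtrsim\|(\Delta-\Delta')_V\|_\op,\\
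|\la\Delta-\Delta',B\ra|\gtrsim\|\Pi_E(\Delta-\Delta')\|_F.
\end{gather*}
Take $Z$ from Proposition~\ref{prop:joint}, and attach to each atom the bounded coordinates
\begin{equation*}
(a,b,y)=\big(\la\mu,u\ra,\ \Delta[u],\ \la\Delta,B_Z\ra\big).
\end{equation*}
The matrix $B-B_Z$ has rank at most $2\operatorname{codim}Z$, so its trace norm is $\lessapprox1$. With \eqref{eq:norming}, this shows that for all pairs of atoms,
\begin{equation}\label{eq:metric}
\begin{split}
|\mu-\mu'|+\|\Delta-\Delta'\|_F\lesssim{}&|a-a'|+|y-y'|+\zeta(\theta)+\zeta(\theta')\\
&+\eps_0^{-\frac1{2k-1}}\big(|b-b'|+\kappa(\theta)+\kappa(\theta')\big).
\end{split}
\end{equation}

It remains to couple the three coordinates. The images of the atoms form a set of at most $2k$ points, which we give the metric $\max(\varrho,|y-y'|)$. We continue to write $\lambda$ for its image. Since $n^{-1/2}=\eps_0^{4k-2}$, Proposition~\ref{prop:joint} and the definition of $Y$ give
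\begin{equation}\label{eq:moments}
\Big|\int h_r(a,b)\,d\lambda\Big|\le Y\eps_0^{4k-2},\qquad\Big|\int h_r(a,b)\,y^l\,d\lambda\Big|\lesssim Y\eps_0^{4k-3}
\end{equation}
for $r\le4k-2$ and $l\le2k-1$.

Let $S$ be a nonempty proper subset of these points, at distance $g$ from the others.
Partition the points into \emph{rows}, the connected components for the relation $|y-y'|<g/(2k)$, and into \emph{columns}, those for the relation $\varrho<g/(2k)$.
A \emph{cell} is the intersection of a row and a column.
Each cell has diameter less than $g$, so $S$ is a union of cells.

The indicator of a row extends to a smooth function of $y$ whose $j$th derivative is $O_j(g^{-j})$.
By Newton's interpolation formula, it agrees on our points with a polynomial in $y$ of degree at most $2k-1$ whose coefficients are $O(g^{-(2k-1)})$.
By \eqref{eq:moments}, the restriction of $\lambda$ to a row thus has moments $|m_r|\lesssim Y\eps_0^{4k-3}g^{-(2k-1)}$ for $r\le 4k-2$.
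If the row has at most $k$ points, Proposition~\ref{prop:mass} with $N=k$ bounds the mass of each of its cells by $CY(\eps_0/g)^{4k-3}$ in absolute value.

At most one row has more than $k$ points.
The masses of its cells are obtained by subtraction from those of the columns, which are at most $CY(\eps_0/g)^{4k-2}$ by Proposition~\ref{prop:mass} with $N=2k$.
As $|\lambda(S)|\le1\le Y$, we conclude that
\begin{equation*}
|\lambda(S)|\lesssim Y(\eps_0/g)^2,
\end{equation*}
whether or not $g\ge\eps_0$.

Lemma~\ref{lem:tree} with $q=2$ now gives a coupling of $\hat G$ and $G$ under which
\begin{equation*}
\int\big(|a-a'|^2+|b-b'|+|y-y'|^2\big)\,d\pi\lesssim Y\eps_0^2.
\end{equation*}
Integrating \eqref{eq:metric} against $\pi$ and using \eqref{eq:residual}, we obtain $W_1(\hat G,G)\lesssim Y\eps$. This proves the upper bound in Theorem~\ref{th:main}.

\section{Lower bounds via Gaussian smoothing}\label{sec:lower}
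We use the following result \cite[Theorem 2.5]{CNW}.
Suppose that two laws $\nu,\nu'$ on $\R$ integrate $e^{\beta x^2}$ for some $\beta>0$, and that their moments first differ at order $r$, by an amount $D$. Then
\begin{equation}\label{eq:CNW}
\lim_{t\to\infty}t^r\,\KLD\big(\nu*\cN(0,t)\,\big\|\,\nu'*\cN(0,t)\big)=\frac{D^2}{2\,r!}.
\end{equation}

\subsection{Proof of Theorem~\ref{th:pair}}
Call a signed measure $\lambda$ on $\R^2$ with exactly $N$ atoms \emph{extremal} if $m_0(\lambda)=\dots=m_{2N-3}(\lambda)=0$, and the differential of $(m_0,\dots,m_{2N-3})$ with respect to its $3N$ parameters is surjective.
The measure $\delta_{(0,0)}-\delta_{(0,1)}$ is extremal with $N=2$.
By Proposition~\ref{prop:mass}, an extremal measure has $m_{2N-2}(\lambda)\ne0$.

Given an extremal $\lambda$, we add an atom of weight $w\tau^{2N-2}$ at $(x/\tau,-1/\tau^2)$, where $\tau>0$ is small, and replace $\lambda$ by a nearby measure $\lambda'$ with $N$ atoms.
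The moments of order at most $2N-1$ of the sum vanish if and only if
\begin{align*}
m_r(\lambda')+w\tau^{2N-2-r}\He_r(x)&=0,\qquad r\le2N-3,\\
m_{2N-2}(\lambda')+w\He_{2N-2}(x)&=0,\\
\tau\,m_{2N-1}(\lambda')+w\He_{2N-1}(x)&=0.
\end{align*}
At $\tau=0$, this system is solved by $\lambda'=\lambda$, any positive root $x$ of $\He_{2N-1}$, and
\begin{equation*}
w=-m_{2N-2}(\lambda)/\He_{2N-2}(x)\ne0.
\end{equation*}
The denominator is nonzero because the roots are simple and $\He'_{2N-1}=(2N-1)\He_{2N-2}$.
At this solution, the first line does not depend on $(w,x)$ and has a surjective differential in $\lambda'$.
The Jacobian of the last two equations in $(w,x)$ is $(2N-1)w\He_{2N-2}(x)^2\ne0$.
By the implicit function theorem, for small $\tau>0$ there is a nearby solution at which the differential is still surjective.
It is an extremal measure with $N+1$ atoms, whose old weights have kept their signs.

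For $N\ge3$, the polynomial $\He_{2N-1}$ has at least two positive roots, and its derivative alternates in sign along them.
So the signs of the fourth and all later weights can be chosen freely.
The first three weights do not all have the same sign, and we can therefore reach an extremal measure with $k$ positive and $k$ negative atoms.
Taking $\tau$ small in the last step, we ensure that the last atom has a larger $a$ coordinate than any other.
Translate in $b$ so that all variances are positive. The positive and negative parts have equal mass, and after normalization they are the required $G$ and $G'$. \qed

\subsection{The dimension-free term}
Let $\nu,\nu'$ be the Gaussian mixtures given by Theorem~\ref{th:pair}.
By Theorem~\ref{th:comparison}, their moments first differ at order $4k-2$.
Convolve them with $\cN(0,t)$ and rescale by $t^{-1/2}$, which turns the component $\cN(a,b)$ into $\cN(a/\sqrt t,1+b/t)$.
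Add $d-1$ independent standard Gaussian coordinates.

Take $t=Cn^{1/(4k-2)}$ with $C$ large.
The two mixing measures then lie in $\cG$, and by \eqref{eq:CNW} the relative entropy between the laws of $n$ samples is at most $1/2$.
The laws of their means are at $W_1$ distance $ct^{-1/2}$.
Le Cam's two-point method \cite[Chapter 2]{Tsy} gives the lower bound $cn^{-1/(8k-4)}$ in both Theorems~\ref{th:main} and~\ref{th:means}.

\subsection{The dimension-dependent terms}
For bounded $d$ these terms are dominated by the previous one, so we may assume that $d$ is large.
The unit sphere of a Euclidean space of large dimension $D$ contains $e^{cD}$ points with $|x\pm x'|\ge1/2$ for all distinct $x,x'$.
Suppose that such points index mixing measures whose targets are at mutual distance at least $cs$, and that $n\KLD(P_G\|\cN(0,I))\le c'D$ for each of them, with $c'$ small.
Then Fano's inequality \cite[Chapter 2]{Tsy} bounds the risk below by a constant times $s$.

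For Theorem~\ref{th:main}, let $A$ run over such a set in $\Sym$, and let $G=\frac12\delta_{(0,sA)}+\frac12\delta_{(0,-sA)}$.
For small $s$, a Gaussian integration gives
\begin{equation*}
\chi^2\big(P_G,\cN(0,I)\big)=\tfrac12\det(I-s^2A^2)^{-1/2}+\tfrac12\det(I+s^2A^2)^{-1/2}-1\lesssim s^4.
\end{equation*}
Since $\KLD\le\chi^2$, we may take $s=c\min\{1,(d^2/n)^{1/4}\}$.

For Theorem~\ref{th:means}, let $\nu$ be the $k$-point Gauss--Hermite rule, whose moments first differ from those of $\cN(0,1)$ at order $2k$.
Let $u$ run over such a set in $\R^d$, and let $G$ be the image of $\nu$ under $x\mapsto(sxu,-s^2uu^\top)$.
The laws of the means are at mutual distance at least $cs$.
Applying \eqref{eq:CNW} with $1+t=s^{-2}$ shows that $\KLD(P_G\|\cN(0,I))\lesssim s^{4k}$ for small $s$.
We may therefore take $s=c\min\{1,(d/n)^{1/(4k)}\}$. This completes the proofs of both theorems.

\section{Auxiliary results}\label{sec:aux}

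\subsection{Proof of Lemma~\ref{lem:signs}}
A bound on the number of sign changes passes to pointwise limits, so we may assume that the variances are distinct and the coefficients nonzero.
We induct on $N$, the case $N=1$ being clear.
If $v$ is the smallest variance, the function is $(f+w\delta_a)*\cN(0,v)$, where $f$ is a combination of $N-1$ Gaussian densities.
For small $\tau$, the function $f+\frac w{2\tau}\mathbf 1_{[a-\tau,a+\tau]}$ has constant sign on $[a-\tau,a+\tau]$, and so has at most two more sign changes than $f$.
Gaussian convolution does not increase the number of sign changes \cite{Kar}. Now let $\tau\to0$. \qed

\subsection{Proof of Lemma~\ref{lem:tree}}
Take a minimum spanning tree.
Deleting an edge $e$, of length $g_e$, cuts off a set $S_e$ with $\dist(S_e,S_e^c)=g_e$.
The flow on the tree with divergence $G-G'$ sends mass $|G(S_e)-G'(S_e)|$ through $e$.
Decompose it into paths, and leave the common mass of $G$ and $G'$ in place.
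This defines a coupling.
The $q$th power of the distance between the ends of a path is at most $N^{q-1}\sum g_e^q$, the sum being over its edges. Summing over the paths proves the lemma. \qed

\subsection{Proof of Lemma~\ref{lem:estimate}}
Let $P$ be one of the products in the definition of $\|\cdot\|_{U,\cA}$. Its symmetric coefficient tensor $T$ has Euclidean norm at most one. If $X\sim\cN(\mu,I+\Delta)$, then
\begin{equation*}
\E\,\eta(X,z)\eta(X,z')=\exp\Big(\la\mu,z+z'\ra+\tfrac12\Delta[z]+\tfrac12\Delta[z']+z^\top(I+\Delta)z'\Big).
\end{equation*}
Apply $P(\partial_z)P(\partial_{z'})$ at the origin.
This writes $\E H_P(X)^2$ as a bounded sum of terms $\la T',(I+\Delta)^{\otimes j}T''\ra$, where $T'$ and $T''$ are contractions of $T$ with copies of $\mu$ and $\Delta$.
Each contraction increases the norm by a factor of at most $R$.
Hence $\E H_P(X)^2\lesssim1$ under every $P_G$, $G\in\cG$.

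Fix a pair $(U_i,\cA_i)$ and let $D=1+\dim U_i+\dim\cA_i$.
Restrict the vectors and matrices to $\frac1{16k}$-nets of the unit balls.
This gives a set $\mathcal P_i$ of at most $e^m$ polynomials, for an integer $2\le m\le CD$.
By multilinearity, $\|\lambda\|_{U_i,\cA_i}\le2\max_{P\in\mathcal P_i}|L_\lambda(P)|$.

We estimate each $L_G(P)$ by the classical median of means \cite{NY}.
If $m\le n$, form $m$ blocks of $\lfloor n/m\rfloor$ samples, and let $\hat L_i(P)$ be a median of the block averages of $H_P$.
These averages have variance at most $\sigma^2=Cm/n$.
By Chebyshev's inequality, the median errs by more than $t\sigma$ with probability at most $2^mt^{-m}$, for $t\ge1$.
A union bound and integration in $t$ give
\begin{equation*}
\E\max_{P\in\mathcal P_i}|\hat L_i(P)-L_G(P)|\lesssim\sqrt{D/n}.
\end{equation*}
If $m>n$, the same bound holds with $\hat L_i(P)=0$.
Let $\hat G$ minimize $\sum_i\omega_i\max_{P\in\mathcal P_i}|\hat L_i(P)-L_{\hat G}(P)|$ over a sufficiently fine finite net of the compact set $\cG$. The triangle inequality finishes the proof. \qed

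\subsection{Proof of Lemma~\ref{lem:direction}}
Discard the zero forms, and normalize the others to have maximum modulus one on the unit sphere.
Restrict them to the span of one maximizer for each, which has dimension at most $J$.
A product of nonzero forms is nonzero, so by compactness $\max_{|u|=1}\prod_i|p_i(u)|\ge c_J$.
At a maximizing $u$, every factor is at most one, and hence at least $c_J$. \qed

\subsection{Proof of Lemma~\ref{lem:pivot}}
Keep the notion of decoupling fixed. We show by induction on $j$ that $j$ pivots suffice, with constant $C_j=2^j-1$, for any space of matrices of dimension at most $j$.
If all its elements satisfy $e_U=0$, take the pivots to be zero.
Otherwise, choose an element $e^*$ and a unit vector $v_1\in U$ with $e^*[v_1]=\|e^*_U\|_\op=1$.
Apply the induction hypothesis to the elements $e'$ with $e'[v_1]=0$, and to the vectors of $U$ decoupled from $v_1$.
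Writing $e=e[v_1]e^*+e'$, we get
\begin{equation*}
\|e_{U'}\|_\op\le|e[v_1]|+C_{j-1}\max_{i\ge2}|e'[v_i]|\le(1+2C_{j-1})\max_i|e[v_i]|,
\end{equation*}
which is the claim. \qed

\subsection{Proof of Lemma~\ref{lem:multi}}
For each $i$, choose a basis $(\phi^j)$ of the span of $\Phi_i$, consisting of elements of $\Phi_i$, whose determinant is maximal in absolute value.
Choose vectors $e^j$ dual to it.
By Cramer's rule, $|\phi(e^j)|\le1$ for all $\phi\in\Phi_i$.
Every $\phi\in\Phi_i$ annihilates $e-\sum_j\phi^j(e)e^j$, so the $i$th argument $e$ of $T$ may be replaced by $\sum_j\phi^j(e)e^j$.
Doing so in every argument gives the expansion. Its coefficients are values of $T$ on dual vectors, and so are at most $\tau$ in absolute value. \qed

\end{document}
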